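\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sone}{\mathbf{S}^1}

\title[Finitely presented groups of critical regularity]
{Finitely presented groups of circle diffeomorphisms with prescribed critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every rational number $r>1$ we construct a finitely presented group, in fact of type $F_\infty$, that acts faithfully on the circle by $C^s$-diffeomorphisms for all $s<r$, but not by $C^r$-diffeomorphisms. For $r\geq 2$ we do the same on the interval. We also determine all the regularities $r\geq 2$ at which a finitely presented group can cease to act non-trivially on the circle: they are exactly the lower limits of computable sequences of rational numbers.
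\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finitely presented groups of homeomorphisms of the circle range from very smooth to not smoothable at all. Thompson's group $T$ acts faithfully by $C^\infty$-diffeomorphisms \cite{GS}. At the other extreme, Lodha \cite{L} enlarged $T$ to a finitely presented simple group of homeomorphisms all of whose $C^1$-actions on the circle are trivial, using an obstruction from \cite{BLT}. This article is about the regularities in between.

Let $X$ be the circle or the interval $[0,1]$. For $s=k+\alpha$, with $k\geq 1$ an integer and $0\leq\alpha<1$, let $\Diff^s_+(X)$ be the group of orientation preserving $C^k$-diffeomorphisms whose $k$-th derivative is $\alpha$-H\"older. The \emph{critical regularity} of a group on $X$ is the supremum of those $s$ for which it embeds in $\Diff_+^s(X)$.

Two kinds of examples are known. Kim and Koberda \cite{KK} proved that every real number $r\geq 1$ is the critical regularity of a \emph{finitely generated} group; see \cite{MW} for another construction and \cite{EN} for higher dimensions. These constructions do not provide finite presentations. Among \emph{finitely presented} groups, the critical regularity has been computed for nilpotent groups \cite{CJN,JNR,EK}, where it is at most $2$ whenever it is finite. Chang, Kim and Koberda ask which numbers are critical regularities of finitely presented groups, and record the values $1$, $3/2$ and $2$ \cite[Question 6.13]{CKK}. We show that all rational numbers greater than $1$ occur.

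\begin{thm}\label{main}
For every rational number $r>1$ there are a group $G$ and a non-trivial element $\gamma\in G$ with the following properties.
\begin{enumerate}
\item $G$ is of type $F_\infty$. In particular it is finitely presented.
\item For every $s<r$, the group $G$ acts faithfully on the circle by $C^s$-diffeomorphisms.
\item The element $\gamma$ acts trivially in every action of $G$ on the circle by $C^r$-diffeomorphisms.
\end{enumerate}
If $r\geq 2$, then $G$ has a subgroup $\Gamma$ containing $\gamma$ that satisfies $(1)$--$(3)$ with the interval in place of the circle.
\end{thm}

We know of no earlier finitely presented group whose critical regularity on $X$ is finite and greater than $2$. The construction also gives irrational values, such as $\log_2(1+\sqrt5)$. Choosing a rational number between two given regularities, we obtain the following.

\begin{cor}
For all real numbers $1\leq s<s'$, some finitely presented subgroup of $\Diff^s_+(\Sone)$ does not embed in $\Diff^{s'}_+(\Sone)$. Moreover, some finite system of group equations and one inequation, without constants, has a solution in the first group and none in the second.
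\end{cor}

The obstruction in \cite{L} excludes all non-trivial actions, not only the faithful ones. For this form of the problem we give a complete answer in the range $r\geq 2$.

\begin{thm}\label{threshold}
For a real number $r\geq 2$ the following are equivalent.
\begin{enumerate}
\item Some finitely presented group acts non-trivially on the circle by $C^s$-diffeomorphisms for every $s<r$, and for no $s>r$.
\item $r$ is the lower limit of a computable sequence of rational numbers.
\end{enumerate}
\end{thm}

Thus $e$, $\pi$ and many non-computable numbers occur. Two limitations should be noted. The groups of Theorem \ref{main} surject onto $T$, so they are not simple. The actions in Theorem \ref{threshold} are not claimed to be faithful, so the full set of values asked for in \cite{CKK} remains undetermined.

The group $G$ is generated by $T$ and finitely many commuting diffeomorphisms. Blow up the dyadic points of the circle to intervals $J_w$ indexed by binary words, and put a copy of one flow in each of them. An additional generator runs the flow in $J_w$ for a time proportional to $\omega_w=\omega_{w_1}\cdots\omega_{w_n}$, where $\omega_0,\omega_1\in(0,1)$. Regularity $C^r$ forces the length of $J_w$ to be at least a constant times $\omega_w^{1/(r-1)}$, and the critical regularity is reached when these lengths stop being summable. We take $\omega_0,\omega_1$ to be algebraic units. All the times then lie in one finitely generated subgroup of $\mathbf R$, and this is what makes $G$ finitely presented.

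Several ingredients have precedents. Comparing slow diffeomorphisms with the lengths of their supports goes back to Tsuboi \cite{Ts} and is central in \cite{KK}. The control of distortion along random words is an idea of Deroin, Kleptsyn and Navas \cite{DKN}. Algebraically, $G$ is a relative of the labelled Thompson groups of \cite{Ta,WZ}, and its finiteness properties are proved by the method of Brown and Stein \cite{Br,St}. The form of Theorem \ref{threshold} is modelled on the description of the entropies of multidimensional shifts of finite type by Hochman and Meyerovitch \cite{HM}.

\section{Preliminaries}

Actions are on the left and preserve orientation, and $[g,h]=ghg^{-1}h^{-1}$. We write $\supp h$ for the open set of points moved by $h$. For a finite binary word $w=w_1\cdots w_n$ and a pair $g_0,g_1$ of maps or of numbers, we put $g_w=g_{w_1}\cdots g_{w_n}$. The manifold $X$ is the circle or the interval, of length $1$.

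\subsection{Displacement and distortion}

If a homeomorphism $h$ preserves a compact interval $J$, put
\[
\|h\|_J=\max_{z\in J}\frac{|h(z)-z|}{|J|}.
\]
Then $\|hh'\|_J\leq\|h\|_J+\|h'\|_J$ and $\|h^{-1}\|_J=\|h\|_J$. A diffeomorphism $g$ has \emph{distortion at most $\kappa$} on $J$ if $\max_J Dg\leq\kappa\min_J Dg$. In that case
\begin{equation}\label{conj}
\|ghg^{-1}\|_{g(J)}\geq\kappa^{-1}\|h\|_J.
\end{equation}

\begin{lem}\label{flat}
Let $h\in\Diff_+^s(X)$ with $s>1$. There is a constant $C$ such that $\|h\|_J\leq C|J|^{s-1}$ whenever $h$ preserves $J$ and an endpoint of $J$ is a non-isolated fixed point of $h$.
\end{lem}

\begin{proof}
By Rolle's theorem, the derivatives of $h-\mathrm{id}$ of order at most $s$ vanish at that endpoint. Taylor's formula gives $|h(z)-z|\leq C|J|^s$ on $J$.
\end{proof}

\begin{lem}\label{distortion}
Let $g_0,g_1\in\Diff^s_+(X)$ with $s>1$, and let $J$ be a compact interval whose images $J_w=g_w(J)$ have pairwise disjoint interiors.
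\begin{enumerate}
\item Let $p_0,p_1>0$ with $p_0+p_1=1$. There are $\kappa$ and sets $W_n\subset\{0,1\}^n$ such that $\sum_{w\in W_n}p_w\geq 1/2$ and $g_w$ has distortion at most $\kappa$ on $J$, for all $n$ and all $w\in W_n$. If $s\geq 2$, one can take $W_n=\{0,1\}^n$.
\item A $C^1$-diffeomorphism $h$ that preserves $J$ and commutes with $g_0$ and $g_1$ is the identity on $J$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $\log Dg_i$ are $\alpha$-H\"older for $\alpha=\min(1,s-1)$, with some constant $H$. By the chain rule, $g_w$ has distortion at most $\exp(H\sum_u|J_u|^\alpha)$ on $J$, where $u$ runs over the proper suffixes of $w$. Since $\sum|J_u|\leq 1$, this settles (1) for $s\geq 2$.

In general, call a word $u$ \emph{bad} if $|J_u|>2p_u$. The sum of $p_u$ over all bad words is at most $1/2$. Let $W_n$ consist of the words of length $n$ with no bad suffix. Then $\sum_{w\in W_n}p_w\geq1/2$. For $w\in W_n$ we have $\sum_u|J_u|^\alpha\leq\sum_{j\geq0}(2\max(p_0,p_1)^j)^\alpha$, which proves (1).

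For (2), note that $h$ preserves each $J_w$, so $Dh$ takes the value $1$ there. As $|J_w|\to0$ when $|w|\to\infty$, uniform continuity of $Dh$ gives $\|h\|_{J_w}\to0$. By \eqref{conj}, $\|h\|_J\leq\kappa\|h\|_{J_w}$ for $w\in W_n$. Hence $\|h\|_J=0$.
\end{proof}

\subsection{Thompson's groups and charts}\label{charts}

Let $D$ be the set of dyadic points of $\mathbf R/\mathbf Z$, and let $D^\circ=D\setminus\{0\}$. A piecewise linear map is \emph{dyadic} if it has finitely many breakpoints, all dyadic, its slopes are powers of $2$, and it sends dyadic points to dyadic points. The group $T$ consists of the dyadic homeomorphisms of $\mathbf R/\mathbf Z$, and $F$ is the stabiliser of $0$.

We use the following facts from \cite{CFP}. Both groups are finitely presented, and $T$ is simple. Every dyadic homeomorphism between closed subintervals of $(0,1)$ with dyadic endpoints extends to an element of $F$. In particular, $F$ is transitive on increasing pairs in $D^\circ$. The stabiliser $F_y$ of $y\in D^\circ$ is isomorphic to $F\times F$. For an open arc $V$ with dyadic endpoints, the group $F(V)$ of elements of $T$ supported in $V$ is isomorphic to $F$.

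Let $I_w\subset[0,1]$ be the standard dyadic interval with address $w$, and let $x_w$ be its midpoint. The map $w\mapsto x_w$ is a bijection onto $D^\circ$. A \emph{chart} is a dyadic embedding $c\colon[0,1]\to\mathbf R/\mathbf Z$. We write $cw$ for the composition of $c$ with the increasing affine map $[0,1]\to I_w$. So $c0$ and $c1$ are the two halves of $c$.

\begin{lem}\label{pingpong}
For every point $\xi\in\mathbf R/\mathbf Z$ and every neighbourhood $V$ of $\xi$, there are $g_0,g_1\in T$ supported in $V$ such that the points $g_w(\xi)$ are pairwise distinct.
\end{lem}

\begin{proof}
Take a closed interval $I\ni\xi$ with dyadic endpoints in the interior of $V$. Let $g_0,g_1$ be supported in $V$ and map $I$ onto disjoint subintervals of $I\setminus\{\xi\}$.
\end{proof}

\begin{lem}\label{hull}
Let $F$ act on $[0,1]$, and let $U_y$, $y\in D^\circ$, be disjoint non-empty open intervals with $g(U_y)=U_{g(y)}$ for $g\in F$. Then there are disjoint compact intervals $J_y\supset U_y$ with $g(J_y)=J_{g(y)}$ such that, as $y'$ tends to $y$ from either side, $U_{y'}$ converges to the corresponding endpoint of $J_y$.
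\end{lem}

\begin{proof}
By transitivity on increasing pairs, $y\mapsto U_y$ is monotone. Let $J_y$ be the set of points lying between all the $U_{y'}$ with $y'<y$ and all those with $y'>y$.
\end{proof}

\subsection{Two rigidity statements}

The first combines Kopell's lemma with H\"older's theorem; see \cite[\S\S 2.2.4, 4.1]{Na}.

\begin{thm}\label{kopell}
Let $h\in\Diff^2_+([0,1])$ and let $U$ be a component of $\supp h$. Every element of $\Diff^2_+([0,1])$ commuting with $h$ preserves $U$. The centraliser $Z$ of $h$ in $\Diff^2_+(\overline U)$ acts freely on $U$. There is an injective homomorphism $\tau\colon Z\to\mathbf R$ with $\tau(h)=1$ such that, for each $z\in U$, the point $g(z)$ is a monotone function of $\tau(g)$.
\end{thm}

It follows that $Z$ is also the centraliser of each of its non-trivial elements.

The second statement is in \cite{GS} for $C^2$-actions, and in \cite[Theorem 4.17]{LM} for actions by homeomorphisms.

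\begin{thm}\label{rigid}
For every non-trivial action of $T$ on $\Sone$ there is a continuous monotone map $q\colon\Sone\to\mathbf R/\mathbf Z$ of degree $\pm1$ that intertwines it with the standard action.
\end{thm}

The fibres of $q$ are points or compact intervals, and only countably many are intervals.

\section{A combinatorial model for the groups $G$ and $\Gamma$}

\subsection{The definition}\label{definition}

Fix an algebraic unit $\theta\in(0,1)$ whose Galois conjugates all have modulus at least $\theta$. Let $\omega_0,\omega_1$ be positive integer powers of $\theta$, and define $r>1$ by
\begin{equation}\label{defr}
\omega_0^{1/(r-1)}+\omega_1^{1/(r-1)}=1.
\end{equation}
We shall prove Theorem \ref{main} for every $r$ of this form.

This includes every rational number $r=1+k/l$ with $k,l\geq1$. Indeed, let $\varphi$ be the golden ratio and $\theta=\varphi^{-1/l}$. Then $\theta$ is a root of $t^{2l}+t^l-1$, and all roots of this polynomial have modulus $\varphi^{\pm1/l}$. Equation \eqref{defr} holds for $\omega_0=\theta^k$ and $\omega_1=\theta^{2k}$. The choice $\omega_0=\omega_1=\theta=\varphi^{-1}$ gives $r=\log_2(1+\sqrt5)$.

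Let $A=\mathbf Z[\theta]\subset\mathbf R$. Its additive group is free abelian of finite rank. For $a\in A$ and $y\in D$, let $\delta_y(a)\colon D\to A$ be the function equal to $a$ at $y$ and to $0$ elsewhere. For a chart $c$, define $e_c(a)\colon D\to A$ by
\[
e_c(a)(y)=
\begin{cases}
\omega_w\,a&\text{if }y=c(x_w)\text{ for some word }w,\\
0&\text{otherwise.}
\end{cases}
\]
These functions satisfy the \emph{splitting relation}
\begin{equation}\label{split}
e_c(a)=e_{c0}(\omega_0a)+\delta_{c(1/2)}(a)+e_{c1}(\omega_1a).
\end{equation}
Let $M$ be the additive group generated by all the $e_c(a)$. By \eqref{split} it contains all the $\delta_y(a)$. The group $T$ acts on $M$ by $g\cdot m=m\circ g^{-1}$, and $g\cdot e_c(a)=e_{gc}(a)$. Put $M^\circ=\{m\in M\mid m(0)=0\}$, fix distinct points $y_1,y_2\in D^\circ$, and define
\[
G=M\rtimes T,\qquad \Gamma=M^\circ\rtimes F,\qquad \gamma=\delta_{y_1}(1)-\delta_{y_2}(1).
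\]

\subsection{Finite presentability}

\begin{prop}\label{finfty}
The groups $G$ and $\Gamma$ are of type $F_\infty$.
\end{prop}

A \emph{subdivision} is a set $v$ of at least two charts, finite in number, whose images cover the circle and have disjoint interiors. Its \emph{height} is the number of charts. The group $T$ acts transitively on the subdivisions of each height, with finite cyclic stabilisers. To \emph{split} a chart $c$ is to replace it by $c0$ and $c1$. Write $v\leq v'$ if $v'$ is obtained from $v$ by a sequence of splittings. This order is directed, since enough splittings make all charts affine maps onto standard dyadic intervals.

For a subdivision $v$ put
\[
M_v=\bigoplus_{c\in v}e_c(A)\ \oplus\ \bigoplus_{c\in v}\delta_{c(0)}(A).
\]
The sum is direct because the summands have disjoint supports. By \eqref{split}, $v\leq v'$ implies $M_v\subset M_{v'}$. Every chart belongs to a subdivision, so $M$ is the directed union of the finitely generated groups $M_v$.

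Let $\mathcal Y$ be the set of pairs $(v,B)$, where $B$ is a coset of $M_v$ in $M$. Put $(v,B)\leq(v',B')$ if $v\leq v'$ and $B\subset B'$. This is a directed poset, and $G$ acts on it by $(m,g)(v,B)=(gv,m+g\cdot B)$. The elements above $(v,B)$ correspond bijectively to the subdivisions above $v$.

Write $(v,B)\preceq(v',B')$ if, in addition, $v'$ is obtained by splitting some of the charts of $v$ once each. The interval between two such elements is a Boolean lattice, whose realisation is a cube. These cubes form a $G$-invariant cube complex $Y\subset|\mathcal Y|$.

\begin{lem}
The complex $Y$ is contractible.
\end{lem}

\begin{proof}
We follow \cite{St}. The space $|\mathcal Y|$ is contractible because $\mathcal Y$ is directed. Suppose that $\mu<\nu$ and $\mu\not\preceq\nu$. For $\zeta\in(\mu,\nu]$, let $\zeta_0$ be the largest element with $\mu\preceq\zeta_0\leq\zeta$. Then $\zeta_0\in(\mu,\nu)$, and the inequalities $\zeta\geq\zeta_0\leq\nu_0$ contract $|(\mu,\nu)|$.

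One obtains $|\mathcal Y|$ from $Y$ by attaching these intervals $|[\mu,\nu]|$ in increasing order of the difference of heights. Each is contractible and is attached along the suspension of $|(\mu,\nu)|$, which is contractible too. So the homotopy type does not change.
\end{proof}

The \emph{descending link} of a vertex is its link in the union of the cubes of which it is the top.

\begin{lem}
The descending link of a vertex of height $n$ is $j$-connected if $j\geq 0$ and $2(j+1)<\lfloor n/2\rfloor$.
\end{lem}

\begin{proof}
We may take the vertex to be $(v,M_v)$. Two adjacent charts of $v$ are the halves $c0,c1$ of a unique chart $c$. To such a pair $i$ associate the group
\[
Q_i=\bigl(e_{c0}(A)\oplus\delta_{c(1/2)}(A)\oplus e_{c1}(A)\bigr)/e_c(A).
\]
A cube with top $(v,M_v)$ is determined by its bottom $(u,B)$. Here $u$ is obtained by merging a set of disjoint adjacent pairs, and $B$ is any element of $M_v/M_u$. This quotient is the direct sum of the groups $Q_i$ over the merged pairs. The descending link is therefore the flag complex whose vertices are the $(i,\beta)$ with $\beta\in Q_i$, two vertices being adjacent when their pairs are disjoint.

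We finish as in \cite{BF}. Choose a simplex $\Delta$ with $\lfloor n/2\rfloor$ vertices. Any vertex is adjacent to all but at most two vertices of $\Delta$. Hence the $j$-skeleton lies in the union of the closed stars of the vertices of $\Delta$. As the complex is flag, every intersection of these stars is the star of a face of $\Delta$, and so is contractible. By the nerve theorem their union is contractible, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finfty}]
The group $G$ is transitive on the vertices of each height, and each vertex is the bottom of finitely many cubes. So $G$ acts cocompactly on the part of $Y$ of height at most $n$. The stabiliser of $(v,M_v)$ is a finite extension of $M_v$. Hence all cell stabilisers are finitely generated and virtually abelian, and so of type $F_\infty$. By the two lemmas and Brown's criterion \cite[Corollary 3.3]{Br}, $G$ is of type $F_\infty$.

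For $\Gamma$, use only the subdivisions that have $0$ as an endpoint, and omit the summand $\delta_0(A)$ from $M_v$. The one change is that the two charts meeting at $0$ cannot be merged. This still leaves $\lfloor n/2\rfloor$ disjoint adjacent pairs.
\end{proof}

\section{Actions below the critical regularity}

\begin{lem}\label{model}
Let $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1<1$. There are a $C^\infty$-action of $T$ on the circle and disjoint compact intervals $J_y$, $y\in D$, with the following properties.
\begin{enumerate}
\item The length of $J_{x_w}$ is a constant multiple of $\lambda_w$.
\item Each $g\in T$ maps $J_y$ onto $J_{g(y)}$, and maps the middle third of $J_y$ affinely onto the middle third of $J_{g(y)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\ell(x_w)=\lambda_w$ and $\ell(0)=1$. The sum of these numbers is finite. On a circle of that length, to be rescaled at the end, arrange intervals $J_y$ of length $\ell(y)$ in the cyclic order of $D$. For a non-empty word $w$, let $\hat I_w$ be the closed arc between the intervals attached to the two endpoints of $I_w$, containing $J_{x_w}$. Since $\ell(x_{wu})=\lambda_w\lambda_u$, the affine map $\hat I_w\to\hat I_{w'}$ has slope $\lambda_{w'}/\lambda_w$ and carries $J_{x_{wu}}$ to $J_{x_{w'u}}$.

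An element $g\in T$ maps the intervals $I_w$ of some finite partition affinely onto intervals $I_{w'}$. Let it act on $\hat I_w$ by the affine map onto $\hat I_{w'}$. For $y\in D$, let $g_-(y)$ and $g_+(y)$ be the resulting slopes immediately to the left and to the right of $J_y$. They do not depend on the partition. The numbers
\[
t_\pm(g,y)=\log\frac{g_\pm(y)\,\ell(y)}{\ell(g(y))}
\]
satisfy $t_\pm(gh,y)=t_\pm(g,h(y))+t_\pm(h,y)$. They vanish unless $y$ is an endpoint of the partition.

Choose smooth flows $\Lambda_-^t$ and $\Lambda_+^t$ on $[0,1]$, supported in $[0,1/3]$ and $[2/3,1]$, whose vector fields equal $z\,\partial_z$ near $0$ and $(z-1)\,\partial_z$ near $1$ respectively. Let $\psi_y\colon[0,1]\to J_y$ be the increasing affine map, and let $g$ act on $J_y$ by
\[
\psi_{g(y)}\circ\Lambda_-^{t_-(g,y)}\Lambda_+^{t_+(g,y)}\circ\psi_y^{-1}.
\]
This agrees with the previous definition if $J_y\subset\hat I_w$. On each of the finitely many other $J_y$ it is smooth, and near the endpoints it is affine with slopes $g_\pm(y)$. So $g$ acts by a $C^\infty$-diffeomorphism. The cocycle identity shows that we have defined an action.
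\end{proof}

Let $\Phi^t$ be a non-trivial smooth flow on $[0,1]$ supported in $[1/3,2/3]$. For a function $m\colon D\to\mathbf R$, let $\Phi^m$ equal $\psi_y\Phi^{m(y)}\psi_y^{-1}$ on each $J_y$ and the identity elsewhere. Then
\begin{equation}\label{equivariance}
\Phi^{m+m'}=\Phi^m\Phi^{m'},\qquad g\Phi^mg^{-1}=\Phi^{g\cdot m}\quad(g\in T).
\end{equation}

\begin{lem}\label{regular}
If $\sigma>0$ and $|m(y)|=O(|J_y|^\sigma)$, then $\Phi^m$ is a $C^s$-diffeomorphism for all $1\leq s<1+\sigma$.
\end{lem}

\begin{proof}
Write $\Phi^m-\mathrm{id}=\sum_yu_y$, where $u_y$ is smooth and supported in $J_y$. For each $j$ we have $|D^ju_y|=O(|m(y)|\,|J_y|^{1-j})$. By interpolation, $\|u_y\|_{C^s}=O(|J_y|^{1+\sigma-s})$, which tends to $0$ with $|J_y|$. The supports are disjoint, so the $C^s$-norm of any finite subsum is at most a fixed multiple of the largest norm of its terms. Thus the series converges in $C^s$. The derivative of $\Phi^m$ is positive on each $J_y$ and equals $1$ elsewhere.
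\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Choose $\sigma$ with $s-1<\sigma<r-1$ and put $\lambda_i=\omega_i^{1/\sigma}$. By \eqref{defr}, $\lambda_0+\lambda_1<1$. Each $m\in M$ lies in some $M_v$ where the charts of $v$ are affine maps onto standard intervals. Since $\omega_w=\lambda_w^\sigma$, it follows that $|m(y)|=O(|J_y|^\sigma)$. By \eqref{equivariance} and Lemma \ref{regular}, the map $(m,g)\mapsto\Phi^mg$ is a $C^s$-action of $G$.

The permutation of the intervals $J_y$ determines $g$, and $\Phi^m$ determines $m$. So the action is faithful. The subgroup $\Gamma$ fixes the middle third of $J_0$ pointwise, and hence acts faithfully on an interval.
\end{proof}

\section{The obstruction to $C^r$-actions}

From now on, $c$ is the affine chart onto $[1/4,1/2]$ and $x=c(1/2)$. Fix $f_0,f_1\in F$ with $f_0c=c0$ and $f_1c=c1$. Then $f_wc=cw$, and the points $f_w(x)=c(x_w)$ are the dyadic points of $(1/4,1/2)$, each occurring once.

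\subsection{The length estimate}

\begin{prop}\label{core}
Let $\Gamma$ act on $X$ by $C^r$-diffeomorphisms. Let $J_y$, $y\in D^\circ$, be compact intervals with disjoint interiors such that $g(J_y)=J_{g(y)}$ for $g\in F$. Suppose that $M^\circ$ preserves each $J_y$, and that the endpoints of $J_y$ are non-isolated in the fixed set of $M^\circ$. Then $\delta_y(A)$ acts trivially on $J_y$.
\end{prop}

\begin{proof}
If $m\in M^\circ$ vanishes on a neighbourhood $V\subset(0,1)$ of $y$, then $m$ commutes with the elements of $F$ supported in $V$. Lemmas \ref{pingpong} and \ref{distortion}(2) therefore give
\begin{equation}\label{local}
m\text{ vanishes near }y\quad\Longrightarrow\quad m\text{ acts trivially on }J_y.
\end{equation}
By transitivity it is enough to treat $y=x$. Put $J=J_x$ and $J_w=f_w(J)$. Let $N\leq M^\circ$ be the subgroup acting trivially on $J$.

\emph{Step 1: $e_c(A)\subset N$.} Suppose that $\|e_c(a)\|_J>0$ for some $a\in A$. Let $(a_j)$ be a $\mathbf Z$-basis of $A$. Since $\omega_w$ is a power of the unit $\theta$, the number $a/\omega_w$ lies in $A$. By the hypothesis on $\theta$, all its Galois conjugates are $O(1/\omega_w)$, and hence so are its coordinates in the basis. Thus $a=\sum_jn_j\omega_wa_j$ with integers $n_j=O(1/\omega_w)$. Subadditivity of the displacement gives $\varepsilon>0$ such that
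\[
\max_j\|e_c(\omega_wa_j)\|_J\geq\varepsilon\,\omega_w\qquad\text{for all }w.
\]

The function $e_c(a_j)-e_{cw}(\omega_wa_j)$ vanishes near $c(x_w)$. By \eqref{local}, on $J_w$ the element $e_c(a_j)$ agrees with
\[
e_{cw}(\omega_wa_j)=f_w\,e_c(\omega_wa_j)\,f_w^{-1}.
\]
Apply Lemma \ref{distortion}(1) to $f_0,f_1$ with $p_i=\omega_i^{1/(r-1)}$, as \eqref{defr} allows. For $w\in W_n$, inequality \eqref{conj} and Lemma \ref{flat} give
\[
\kappa^{-1}\varepsilon\,\omega_w\leq\max_j\|e_c(a_j)\|_{J_w}\leq C|J_w|^{r-1}.
\]
So there is $\varepsilon'>0$ with $|J_w|\geq\varepsilon'p_w$ for all $n$ and $w\in W_n$. Then $\sum_{|w|=n}|J_w|\geq\varepsilon'/2$ for every $n$. This is impossible, as all the $J_w$ have disjoint interiors.

\emph{Step 2: $\delta_x(A)\subset N$.} The subgroup $N$ is invariant under $F_x$. The quotient $M^\circ/N$ acts faithfully on an interval, so it is torsion-free. Choose $g\in F_x$ with $g(c0)=c01$ and $g(c1)=c1$. By Step 1, \eqref{split} and \eqref{local}, we have modulo $N$
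\begin{align*}
0\equiv g\cdot e_c(a)&=e_{c01}(\omega_0a)+\delta_x(a)+e_{c1}(\omega_1a),\\
0\equiv e_c(a)&\equiv e_{c01}(\omega_1\omega_0a)+\delta_x(a)+e_{c1}(\omega_1a).
\end{align*}
Subtracting gives $e_{c01}((1-\omega_1)\omega_0A)\subset N$. As $(1-\omega_1)\omega_0A$ has finite index in $A$, we get $e_{c01}(A)\subset N$. Symmetrically $e_{c10}(A)\subset N$, and so $e_{c1}(A)\subset N$ by \eqref{split} and \eqref{local}. The second congruence now shows that $\delta_x(a)\in N$.
\end{proof}

\subsection{Actions on the circle}

\begin{proof}[Proof of Theorem \ref{main}(3) for $G$]
Let $G$ act on $\Sone$ by $C^r$-diffeomorphisms. The elements $\delta_{y_1}(1)$ and $\delta_{y_2}(1)$ are conjugate under $T$, so $\gamma$ acts trivially if $T$ does. Otherwise let $q$ be given by Theorem \ref{rigid}.

We claim that $M$ fixes every point $z$ that is an entire fibre of $q$. Being abelian, $M$ preserves a probability measure $\mu$. Being normal, it also preserves $g_*\mu$ for each $g\in T$. Choose $\xi\neq q(z)$ that is not an atom of $q_*\mu$. There are $g_n\in T$ that map the complements of shrinking neighbourhoods of $\xi$ into shrinking neighbourhoods of $q(z)$. Then $(g_n)_*\mu$ converges to the Dirac mass at $z$, which proves the claim.

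Each endpoint of a non-trivial fibre is a limit of such points $z$. So $M$ preserves every fibre $J_\xi=q^{-1}(\xi)$, and the endpoints are non-isolated in the fixed set of $M$. Let $y\in D^\circ$. If $\xi\neq y$, then $\delta_y(1)$ acts trivially on $J_\xi$, by Lemmas \ref{pingpong} and \ref{distortion}(2). If $J_y$ is not a point, then $\delta_y(1)$ acts trivially on $J_y$ by Proposition \ref{core}. Hence every such $\delta_y(1)$ acts trivially on the circle, and so does $\gamma$.
\end{proof}

\subsection{Actions on the interval}

\begin{proof}[Proof of Theorem \ref{main}(3) for $\Gamma$]
Let $r\geq2$ and let $\Gamma$ act on $[0,1]$ by $C^r$-diffeomorphisms. Suppose that $\supp\gamma$ has a component $U$. By Theorem \ref{kopell}, $M^\circ$ preserves $U$ and acts on it through the abelian centraliser $Z$ of $\gamma$. For some $y\in\{y_1,y_2\}$, the element $\delta_y(1)$ is non-trivial on $U$. Then $U$ is a component of its support, so $F_y$ also preserves $U$ and acts through $Z$.

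Suppose that $\delta_{y'}(1)$ were non-trivial on $U$ for some other $y'\in D^\circ$. Then $F_{y'}$ would act on $U$ through $Z$ as well. The group generated by $F_y$ and $F_{y'}$ is transitive on $D^\circ$ and contains $F_y$, so it is $F$. Thus all of $\Gamma$ would act on $U$ through $Z$. This is impossible, since $\gamma$ is a commutator in $\Gamma$.

It follows that the intervals $U_{g(y)}=g(U)$, $g\in F$, are well defined and disjoint. Their endpoints are fixed by $M^\circ$. The intervals given by Lemma \ref{hull} then satisfy the hypotheses of Proposition \ref{core}. So $\delta_y(1)$ is trivial on $U$, a contradiction.
\end{proof}

\section{Non-trivial actions and computability}

In this section we prove Theorem \ref{threshold}. The times $\omega_w$ are replaced by the output of a machine, which is then encoded in a finite presentation.

\subsection{Linear machines}

A \emph{linear machine} has finitely many real registers with integer initial values, finitely many states including an initial one, and finitely many transitions between states. Each transition has a \emph{guard}, which is a finite set of homogeneous linear equations in the registers, and an \emph{update}, which is a linear map applied to the registers. All coefficients are rational.

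A \emph{run} is an infinite sequence of consecutive transitions from the initial state, each taken at a moment when its guard holds. A machine may have many runs. A run is \emph{decaying} if all registers tend to $0$ along it.

\begin{lem}\label{machine}
Let $r>1$ be the lower limit of a computable sequence of rationals. There is a linear machine with exactly one decaying run. In this run, the value of each register at time $n$ is $O(2^{-\sigma n})$ for every $\sigma<r-1$. Moreover, one register has positive values $\eta_n$ with $\liminf\frac1n\log_2(1/\eta_n)=r-1$.
\end{lem}

\begin{proof}
Fix an integer $C>r-1$ and put $K=4^C$. There are computable integers $0\leq a_j\leq b_j$, with $b_j\to\infty$, such that $\liminf a_j/b_j=(r-1)/C$.

\emph{Counters.} One register holds $K^{-n}$ at time $n$. An integer counter with value $N$ is stored as $NK^{-n}$. Then leaving a counter unchanged, adding $\pm1$ to it and copying it are linear updates, and $N=0$ is an allowed guard.

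A \emph{countdown} from $N$ is the following loop. Copy $N$ to a scratch counter. At each step either exit, under the guard that the scratch counter is $0$, or decrease it by $1$. An extra register is given the current value of $K^{-n}$ on entry, stays constant during the loop, and is set to $0$ on exit. A run that never exits is not decaying. So in a decaying run a countdown is entered only with $N\geq0$, and it performs exactly $N$ decrements.

To test a non-negative counter $N$, offer two branches: one with guard $N=0$, and one that performs a countdown from $N-1$. A decaying run must take the correct branch. In this way we can simulate any deterministic counter machine, and hence compute any computable sequence \cite{Mi}.

\emph{The program.} We run two processes simultaneously, by taking the product of their sets of states. They share a clock, which is a counter that increases at every step.

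For $j=1,2,\dots$, the first process computes $a_j$, $b_j$ and $b_j-a_j$. It then performs $j$ countdowns from the current value of the clock. Finally, at a time that we call $t_j$, it copies $a_j$ and $b_j-a_j$ to two output counters.

The second process repeats a cycle. It reads both output counters, counts down from the first value, and then counts down from the second. The steps of the first of these countdowns are \emph{marked}. The register $\eta$ starts at $1$, is multiplied by $2^{-C}$ at each marked step, and is otherwise unchanged.

\emph{Estimates.} Only the correct run can be decaying, and we now consider that run. All counters start at $0$ and are at most $n$ at time $n$. Hence $t_j\geq jt_{j-1}$ and $b_j\leq t_j/j$. Let $m(n)$ be the number of marked steps up to time $n$. A cycle that uses the $j$-th output has $b_j+O(1)$ steps, of which $a_j+O(1)$ are marked. So, as $j\to\infty$,
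\[
m(n)=m(t_j)+\frac{a_j}{b_j}(n-t_j)+o(n)\qquad(t_j\leq n\leq t_{j+1}).
\]
It follows that $m(t_{j+1})/t_{j+1}=a_j/b_j+o(1)$. For $t_j\leq n\leq t_{j+1}$, the ratio $m(n)/n$ is then within $o(1)$ of a convex combination of $a_{j-1}/b_{j-1}$ and $a_j/b_j$. Thus $\liminf m(n)/n=(r-1)/C$, which gives the assertions about $\eta_n=2^{-Cm(n)}$.

A countdown entered at time $n$ ends by time $2n+O(1)$. So all the other registers are $O(K^{-n/2})=O(2^{-Cn})$. In particular the correct run is decaying.
\end{proof}

\subsection{A finite presentation for a machine}

\begin{prop}\label{encode}
Given a linear machine and an integer $K\geq2$, there are a finitely presented group $P$ and an element $\gamma\in P$ with the following properties.
\begin{enumerate}
\item Suppose that $1<2^\sigma\leq K$ and that some run has all registers $O(2^{-\sigma n})$. Then for each $1\leq s<1+\sigma$, the group $P$ acts by compactly supported $C^s$-diffeomorphisms of $(0,1)$ with $\gamma$ acting non-trivially.
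\item Suppose that $P$ acts on $[0,1]$ by $C^s$-diffeomorphisms, $s\geq2$, with $\gamma$ acting non-trivially. Then each register $z$ can be assigned real values $z(w)$, indexed by binary words, which follow a run along every sequence of words $\emptyset,\ i_1,\ i_2i_1,\ i_3i_2i_1,\dots$ and satisfy
\begin{equation}\label{summable}
\sum_w\min(1,|z(w)|)^{1/(s-1)}<\infty.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: constraints.} A \emph{variable} is an unknown real function on binary words. One distinguished variable is $R(w)=K^{-|w|}$. We use four kinds of constraints, with integers $n_j,n$. Those involving $w$ and $i$ are imposed for all words $w$ and for $i=0,1$:
\[
\sum_j n_jz_j(w)=0,\qquad z(iw)=z'(w),\qquad z(\emptyset)=n,\qquad z(w)z'(w)=0.
\]
For each register $z$ and each transition $t$, introduce variables $z,z^+,z_t,u_t,u_t^+$, and impose the following.
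\begin{itemize}
\item $\sum_tu_t=R$, and $u_tu_{t'}=0$ for $t\neq t'$. Thus at each word exactly one transition $t$ is \emph{active}, meaning that $u_t\neq0$.
\item $z=\sum_tz_t$, and $z_tu_{t'}=0$ for $t\neq t'$. Thus $z_t=z$ if $t$ is active, and $z_t=0$ otherwise.
\item The vector $(z_t)_z$ satisfies the guard of $t$. The vector $(z^+)_z$ is the sum over $t$ of the update of $t$ applied to $(z_t)_z$.
\item $z(iw)=z^+(w)$ and $u_t(iw)=u_t^+(w)$. Also $u_tu_{t'}^+=0$ unless $t'$ starts where $t$ ends.
\item $z(\emptyset)$ is the initial value of $z$, and $u_t(\emptyset)=0$ unless $t$ starts at the initial state.
\end{itemize}
After clearing denominators, these are finitely many constraints of the four kinds. A solution follows a run along each sequence $\emptyset,i_1,i_2i_1,\dots$. Conversely, a run gives a solution that depends only on $|w|$.

\emph{Step 2: the presentation.} Start with $F$ and two further generators $d,b$, both commuting with the finitely generated group $F_x$. For $y=g(x)$ put $d_y=gdg^{-1}$ and $b_y=gbg^{-1}$. Require $d,b$ to commute with $d_y,b_y$ for one point $y>x$. By transitivity on increasing pairs, $d_y,b_y$ then commute with $d_{y'},b_{y'}$ whenever $y\neq y'$. Put $\gamma=[d,b]$.

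Write $h\sim1$ for the two relations saying that $h$ commutes with $d$ and $b$. Write $h\approx1$ for the finitely many relations saying that, in addition, $h$ commutes with $F((1/4,1/2))$. In the latter case $h$ commutes with $d_y$ and $b_y$ for all $y=c(x_w)$.

Add a generator for each variable, including $R$, and make it commute with $R$. Add one more generator $Q$, and the relations
\begin{equation}\label{reference}
d^{-1}R\sim1,\quad b^{-1}Q\sim1,\quad R^{-1}f_i^{-1}R^Kf_i\approx1,\quad Q^{-1}f_i^{-1}Q^Kf_i\approx1
\end{equation}
for $i=0,1$. Encode the constraints of the first three kinds by
\[
\prod_jz_j^{n_j}=1,\qquad (z')^{-1}f_i^{-1}zf_i\approx1,\qquad d^{-n}z\sim1.
\]
For each constraint $zz'=0$, add two new generators $Q_1,Q_2$ and the relations
\begin{equation}\label{disjoint}
Q=Q_1Q_2,\qquad [z,Q_1]=[z',Q_2]=1.
\end{equation}
This defines $P$.

\emph{Step 3: proof of (1).} Choose $\sigma'$ with $s-1<\sigma'<\sigma$, and apply Lemma \ref{model} with $\lambda_0=\lambda_1=2^{-\sigma/\sigma'}<1/2$. Take smooth flows $\Phi,\Psi$ supported in $[1/3,2/3]$ whose time-one maps do not commute. Let $d$ and $b$ act on $J_x$ by these time-one maps, and trivially elsewhere.

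Take the solution given by the run. A variable $z$ acts on $J_{c(x_w)}$ by $\Phi^{z(w)}$, and $Q$ acts there by $\Psi^{R(w)}$. Both act trivially off these intervals. In \eqref{disjoint}, let $Q_1$ be the part of $Q$ on the intervals where $z(w)=0$, and let $Q_2$ be the remaining part.

All the times are $O(2^{-\sigma|w|})=O(|J_{c(x_w)}|^{\sigma'})$, so these maps are $C^s$ by Lemma \ref{regular}. By \eqref{equivariance}, the left side of each relation $h\sim1$ has the form $\Phi^m$ or $\Psi^m$ with $m(x)=0$. For a relation $h\approx1$, the function $m$ vanishes on all of $(1/4,1/2)$. So these relations hold, and the others are immediate. The whole group fixes the middle third of $J_0$ pointwise, and we cut the circle there.

\emph{Step 4: proof of (2).} For a component $U$ of $\supp d$, call an element of $P$ \emph{adapted} to $U$ if it preserves $U$ and commutes with $d$ on $U$. Since $\gamma$ acts non-trivially, we can fix $U$ so that $b$ is not adapted to it. Let $Z$ and $\tau$ be given by Theorem \ref{kopell} for $d$ and $U$.

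An element $h$ commuting with $d$ and $b$ is trivial on $U$. Otherwise it would restrict to a non-trivial element of $Z$, and Theorem \ref{kopell} applied to $h$ would make $b$ adapted. In particular $F_x$, and $d_y$ for $y\neq x$, are trivial on $U$. So the intervals $U_{g(x)}=g(U)$, $g\in F$, are well defined and disjoint. Put $U_w=f_w(U)$. A relation $h\approx1$ makes $h$ trivial on every $U_w$. Whenever $f_w^{-1}hf_w$ is adapted to $U$, put
\[
h(w)=\tau(f_w^{-1}hf_w).
\]

We show by induction that $R(w)$ is defined and equals $K^{-|w|}$. On $U$ we have $R=d$. By \eqref{reference}, $f_i^{-1}R^Kf_i=R$ on $U_w$. Hence $U_{iw}$ is a component of $\supp R^K=\supp R$. The element $f_{iw}^{-1}Rf_{iw}$ thus preserves $U$, and its $K$-th power restricts to a non-trivial element of $Z$. So it is adapted, and $KR(iw)=R(w)$.

In contrast, $f_w^{-1}Qf_w$ is never adapted. Indeed $Q=b$ on $U$, and if $f_{iw}^{-1}Qf_{iw}$ were adapted, then \eqref{reference} would make $f_w^{-1}Qf_w$ adapted.

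Each variable $z$ commutes with $R$, so $z(w)$ is defined for all $w$. The constraints of the first three kinds follow directly from the relations. If $z(w)$ and $z'(w)$ in \eqref{disjoint} were both non-zero, then $f_w^{-1}Q_1f_w$ and $f_w^{-1}Q_2f_w$ would be adapted. So would their product $f_w^{-1}Qf_w$, which is impossible. We have therefore obtained a solution.

Let $J\supset U$ be the interval given by Lemma \ref{hull}, and put $J_w=f_w(J)$. A variable $z$ fixes the endpoints of all the $U_u$. So it preserves $J_w$, and the endpoints of $J_w$ are non-isolated fixed points of $z$. If $z(w)\neq0$, then the power $\lceil1/|z(w)|\rceil$ of $f_w^{-1}zf_w$ has $|\tau|\geq1$. This power moves each point of $U$ at least as far as one of $d^{\pm1}$ does. Subadditivity gives
\[
\|f_w^{-1}zf_w\|_J\geq\varepsilon\min(1,|z(w)|),
\]
with $\varepsilon>0$ independent of $w$. By Lemma \ref{distortion}(1) with $s\geq2$, inequality \eqref{conj} and Lemma \ref{flat}, we get $\min(1,|z(w)|)=O(|J_w|^{s-1})$. As the $J_w$ are disjoint, \eqref{summable} follows.
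\end{proof}

\begin{cor}\label{intervalthreshold}
Let $r\geq2$ be the lower limit of a computable sequence of rationals. There are a finitely presented group $P$ and $\gamma\in P$ with the following properties. For each $s<r$, the element $\gamma$ is non-trivial in some compactly supported $C^s$-action of $P$ on $(0,1)$. For each $s>r$, it is trivial in every $C^s$-action of $P$ on $[0,1]$.
\end{cor}

\begin{proof}
Apply Proposition \ref{encode} to the machine of Lemma \ref{machine}, with $K\geq2^{r-1}$. Part (1) gives the first assertion. In the situation of part (2), condition \eqref{summable} makes all the runs that occur decaying. So $\eta(w)=\eta_{|w|}$ for all $w$, and $\sum_n2^n\eta_n^{1/(s-1)}<\infty$. This forces
\[
s-1\leq\liminf\tfrac1n\log_2(1/\eta_n)=r-1.\qedhere
\]
\end{proof}

\subsection{From one element to the whole group}

We need three known facts. First, the standard action of $T$ is topologically conjugate to a $C^\infty$-action \cite{GS}. Second, for non-integer $s>1$, every compactly supported $C^s$-diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms. Here perfectness is Mather's theorem \cite{Ma}, in the H\"older form given in \cite{KK,CKK}, and the bound follows from \cite[Theorem 2.2]{BIP}. Third, if $u,v$ are supported in a set $E$ with $t(E)\cap E=\emptyset$, then Higman's identity holds:
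\begin{equation}\label{higman}
[u,v]=[[u,t],v]=(utu^{-1})\,t^{-1}\,(vtv^{-1})\,\bigl((vu)t^{-1}(vu)^{-1}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{threshold}, $(2)\Rightarrow(1)$]
Let $P,\gamma$ be as in Corollary \ref{intervalthreshold}. Give $\mathbf R/\mathbf Z$ a smooth structure in which $T$ is smooth. Choose open arcs $E_0,E,V$ with dyadic endpoints and an element $t\in T$ such that
\[
\overline{E_0}\subset E,\qquad V\cap E=\emptyset,\qquad t(E)\cap E=\emptyset.
\]
Choose non-commuting elements $u_0,v_0\in F(E_0)$.

For each of the finitely many generators $g$ of $P$, take eight copies $T_{g,1},\dots,T_{g,8}$ of $T$, and let $t_{g,j}\in T_{g,j}$ be the copy of $t$. Let $P^*$ be the free product of $P$, $T$ and all these copies, modulo the following finitely many relations.
\begin{enumerate}
\item[(a)] $P$ commutes with $F(V)\leq T$, and $F(V)$ is identified with its copy in each $T_{g,j}$.
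\item[(b)] $g=t_{g,1}\,t_{g,2}^{-1}\,t_{g,3}\,t_{g,4}^{-1}\,t_{g,5}\,t_{g,6}^{-1}\,t_{g,7}\,t_{g,8}^{-1}$ for each generator $g$ of $P$.
\item[(c)] $[u_0,v_0]=[[u_0,\gamma],v_0]$.
\end{enumerate}
Since $T$ is simple, (c) shows that a homomorphism killing $\gamma$ kills $T$. By (a) and (b), a homomorphism killing $T$ kills $P^*$.

Let $1<s<r$ be a non-integer. Take an action of $P$ from Corollary \ref{intervalthreshold}, and conjugate it smoothly so that it is compactly supported in $E$ and $\gamma(E_0)\cap E_0=\emptyset$. Then (c) holds by \eqref{higman}. Write each generator $g$ as a product of two commutators supported in $E$. By \eqref{higman}, relation (b) holds if $T_{g,j}$ acts as $h_{g,j}Th_{g,j}^{-1}$ for suitable $C^s$-diffeomorphisms $h_{g,j}$ supported in $E$. These commute with $F(V)$, so (a) holds too. Thus $P^*$ acts non-trivially by $C^s$-diffeomorphisms, for $s$ arbitrarily close to $r$.

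Now suppose that $P^*$ acts non-trivially by $C^s$-diffeomorphisms with $s>r$. Then $T$ acts non-trivially; let $q$ be given by Theorem \ref{rigid}. Let $H\leq F(V)$ consist of the elements compactly supported in $V$. The group $H$ has no fixed point in $q^{-1}(V)$. By Lemmas \ref{pingpong} and \ref{distortion}(2), it acts trivially on the fibre over each point outside $V$. So the arc $q^{-1}(V)$ is exactly the set of points moved by $H$.

As $P$ commutes with $H$, it preserves this arc and fixes its endpoints. Cut the circle at one of them. By Corollary \ref{intervalthreshold}, $\gamma$ acts trivially. Hence $P^*$ acts trivially, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}, $(1)\Rightarrow(2)$]
Fix a finite presentation of the group. For a non-integer rational $s>1$ and an integer $N\geq1$, let $\mathcal K(s,N)$ be the set of actions on the circle with the following properties.
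\begin{itemize}
\item Each generator is $N$-bi-Lipschitz.
\item The lift of each generator has finite differences of order $\lceil s\rceil$ and step $h$ bounded by $Nh^s$, for $0<h\leq1$.
\item Some generator moves some point a distance at least $1/N$.
\end{itemize}
By the description of H\"older classes through finite differences, $\bigcup_N\mathcal K(s,N)$ is the set of non-trivial $C^s$-actions.

Record an action by the values of the generators at the dyadic points. This places $\mathcal K(s,N)$ in a countable product of circles. The Lipschitz bound ensures that a failure of any of the three conditions, or of a relation, is detected by finitely many of these values to finite precision. So the complement of $\mathcal K(s,N)$ is the union of a computably enumerable family of basic open sets. By compactness, there is an algorithm that halts on input $(s,N)$ exactly when $\mathcal K(s,N)$ is empty.

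Put $\rho(s,N,j)=0$ if it has halted after $j$ steps, and $\rho(s,N,j)=s$ otherwise. Then $\rho$ is computable, and
\[
r=\sup_{s,N}\ \inf_j\ \rho(s,N,j).
\]
The real numbers of this form are exactly the lower limits of computable sequences of rationals \cite{ZW}.
\end{proof}

\section{Open questions}

For a simple group, faithful and non-trivial actions coincide. So if a finitely presented simple group has finite critical regularity $r\geq2$ on the circle, then $r$ satisfies condition (2) of Theorem \ref{threshold}.

\begin{question}
Is there a finitely presented simple group whose critical regularity on the circle is finite and greater than $2$?
\end{question}

The values obtained with faithful actions are the solutions of \eqref{defr}. They are all computable, so they form a smaller set than the one allowed by Theorem \ref{threshold}.

\begin{question}
Is every computable number $r>1$ the critical regularity of a finitely presented group? Is $\pi$?
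\end{question}

The groups of Theorem \ref{main} do not attain their critical regularity, whereas \cite{KK} provides finitely generated groups that do.

\begin{question}
Given a rational number $r>2$, is there a finitely presented subgroup of $\Diff^r_+(\Sone)$ that embeds in $\Diff_+^s(\Sone)$ for no $s>r$?
\end{question}

\end{document}
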